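\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{question}[Theorem]{Question}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{Theorem}{section}

\begin{document}
\title[The Kneser--Poulsen inequality up to a linear factor]
{The Kneser--Poulsen inequality for parallel sets up to a factor linear in the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Kneser--Poulsen conjecture asserts that the volume of the $r$-parallel set of a bounded set in $\R^d$ cannot grow when the set is replaced by a $1$-Lipschitz image. Kneser showed in 1955 that it grows at most by the factor $3^d$. We replace this exponential factor by $55d$. For unions of balls with arbitrary radii we obtain a factor of order $d\log d$, and for intersections of balls the factor $e\sqrt d$. The proof recovers the volume at a single radius from Gaussian averages over all radii. It rests on a Tauberian estimate for log-concave families of functions with a Kneser property. As an application, the conjectured inequality is obtained without any extra factor for unions of balls and maps whose Lipschitz constant is slightly smaller than one.
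\end{abstract}
\maketitle

\section{Introduction}

For a nonempty bounded set $A\subset\R^d$ and $r>0$, we write $A_r$ for the set of points at distance at most $r$ from $A$, and $V_A(r):=\vol(A_r)$ for its Lebesgue measure. The closed ball with centre $x$ and radius $r$ is $B(x,r)$.

By moving points towards their nearest points in $A$, Kneser \cite{Kneser} proved that
\begin{equation}\label{eq:kneser}
V_A(\sigma b)-V_A(\sigma a)\le\sigma^d\bigl(V_A(b)-V_A(a)\bigr),\qquad 0<a\le b,\quad \sig\ge1,
\end{equation}
see also Stach\'o \cite{Stacho}. In particular, $V_A(\sigma r)\le\sigma^dV_A(r)$. Rataj and Winter \cite{RW} used \eqref{eq:kneser} as a Tauberian condition. They compared two nearby radii to turn information on an integrated quantity, the volume, into information on its integrand, the surface area, at each single radius. We apply this principle to a different problem, which was raised by Kneser in the same paper \cite{Kneser} and by Poulsen \cite{Poulsen}.

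Let $p=(p_1,\dots,p_N)$ and $q=(q_1,\dots,q_N)$ be configurations of points in $\R^d$. We call $q$ a \emph{contraction} of $p$ if $|q_i-q_j|\le|p_i-p_j|$ for all $i,j$. Given radii $r_1,\dots,r_N>0$, put
\[
U_p:=\bigcup_{i=1}^NB(p_i,r_i)\quad\text{and}\quad I_p:=\bigcap_{i=1}^NB(p_i,r_i),
\]
and define $U_q$ and $I_q$ with the same radii. The \emph{Kneser--Poulsen conjecture} states that
\begin{equation}\label{eq:KP}
\vol(U_q)\le\vol(U_p)
\end{equation}
whenever $q$ is a contraction of $p$. In its original form all radii are equal. It then says that $V_{f(A)}(r)\le V_A(r)$ for every bounded set $A$ and every $1$-Lipschitz map $f:A\to\R^d$. The companion conjecture for intersections, see Gromov \cite{Gromov} and Klee and Wagon \cite{KW}, is $\vol(I_p)\le\vol(I_q)$. We collect the principal known results, none of which is needed in our proofs.

\begin{Theorem}\label{thm:known}\cite{Kneser,Csikos,BC,Gorbovickis}
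Let $q$ be a contraction of $p$ in $\R^d$.
\begin{enumerate}
\item[(a)] If all radii are equal, then $\vol(U_q)\le3^d\vol(U_p)$.
\item[(b)] Both conjectures hold if $p$ can be moved to $q$ by a piecewise smooth motion in $\R^{d+2}$ during which no distance increases. Such a motion always exists for $d\le2$.
\item[(c)] Inequality \eqref{eq:KP} holds if all radii are equal and exceed a threshold depending on $p$ and $q$.
\end{enumerate}
\end{Theorem}

Further special contractions are treated by Bezdek and Nasz\'odi \cite{BN}. For general contractions in general dimension, inequalities are known which average over the radius. Mourtada \cite{Mourtada} proved that the Wills functional, a Gaussian average of $V_A$, decreases under contractions, and Aishwarya and Li \cite{AL} established entropic versions of the conjecture. At a fixed radius, however, we know of no earlier bound with a factor that is subexponential in $d$.

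The purpose of this note is to remove the exponential loss. We prove that
\begin{equation}\label{eq:main}
V_{f(A)}(r)\le55\,d\;V_A(r)
\end{equation}
for all bounded sets $A\subset\R^d$, all $1$-Lipschitz maps $f:A\to\R^d$ and all $r>0$, see Theorem~\ref{thm:parallel}. For the volume radius $V^{1/d}$, the factor $3$ in Theorem~\ref{thm:known}(a) thus becomes $1+O(d^{-1}\log d)$. We do not prove \eqref{eq:KP} itself. What is settled here is the asymptotic form of the conjecture, in which a factor $e^{o(d)}$ is allowed.

We start from Gaussian averages. If $V_A$ were log-concave, its value at $r$ could be estimated from a single such average, with a variance adapted to the growth rate of $V_A$ at $r$. But parallel volumes of nonconvex sets lack the concavity properties of the convex case, cf.~\cite{FM}, and different parts of a set may grow at very different rates. In Section~\ref{sec:gauss} we therefore cut space into convex cells, one for each ball, in a way that depends on the variance. The volume within each cell is log-concave and has a Kneser property, jointly in the radius and in the parameters of the decomposition. In Section~\ref{sec:comparable} we prove a Tauberian estimate for such functions by interpolating between two neighbouring variances, and we deduce \eqref{eq:main}. The Kneser property limits the range of variances that is needed, and this is the only point where the dimension enters.

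Section~\ref{sec:general} extends the result to arbitrary radii, at the cost of a factor of order $\log d$. Intersections are considered in Section~\ref{sec:inter}. They are much easier, since they are convex. In Section~\ref{sec:strict} we derive a case in which the conjectured inequality holds exactly.

\section{Gaussian averages and cells}\label{sec:gauss}

The following comparison is not new. It can be deduced from Theorem~\ref{thm:known}(b), applied in $\R^{2d}$, and for equal weights its first part is the result of \cite{Mourtada} mentioned above. We include a direct proof by Gaussian interpolation, in the manner of Kahane \cite{Kahane}.

\begin{Proposition}\label{prop:gauss}
Let $q$ be a contraction of $p$, let $\lambda>0$ and $w_1,\dots,w_N\ge0$. Then
\begin{align}
\int_{\R^d}\max_iw_ie^{-\lambda|x-q_i|^2}\,dx&\le\int_{\R^d}\max_iw_ie^{-\lambda|x-p_i|^2}\,dx,\label{eq:max}\\
\int_{\R^d}\min_iw_ie^{-\lambda|x-q_i|^2}\,dx&\ge\int_{\R^d}\min_iw_ie^{-\lambda|x-p_i|^2}\,dx.\label{eq:min}
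\end{align}
\end{Proposition}
\begin{proof}
By scaling and continuity we may assume that $\lambda=\frac12$ and that all $w_i$ are positive. For $|m|>1$, let $F(z):=(\sum_iz_i^m)^{1/m}$ on $(0,\infty)^N$. This function is homogeneous of degree one, so its second derivatives satisfy $\sum_jz_jF_{ij}(z)=0$. Moreover,
\[
F_{ij}(z)=(1-m)F(z)^{1-2m}z_i^{m-1}z_j^{m-1}\quad\text{for }i\ne j.
\]
Let $G$ and $G'$ be independent standard Gaussian vectors in $\R^d$. For $t\in[0,1]$, put
\[
X_i:=\sqrt t\,\langle G,p_i\rangle+\sqrt{1-t}\,\langle G',q_i\rangle,\qquad Z_i:=w_i\exp\bigl(X_i-\tfrac12\E X_i^2\bigr),
\]
and $\varphi(t):=\E F(Z)$. By homogeneity,
\[
(2\pi)^{d/2}\varphi(1)=\int_{\R^d}F\bigl((w_ie^{-|x-p_i|^2/2})_i\bigr)\,dx,
\]
and the same formula holds for $\varphi(0)$ with $q$ in place of $p$.

The functions $F$, $z_iF_i$ and $z_iz_jF_{ij}$ are bounded in absolute value by a multiple of $\sum_kz_k$. Hence we may differentiate and use Gaussian integration by parts. The first order terms cancel against the derivatives of $\frac12\E X_i^2$. With $a_{ij}:=\E[Z_iZ_jF_{ij}(Z)]$ we get, for $0<t<1$,
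\begin{align*}
\varphi'(t)&=\frac12\sum_{i,j}\bigl(\langle p_i,p_j\rangle-\langle q_i,q_j\rangle\bigr)a_{ij}\\
&=-\frac14\sum_{i\ne j}\bigl(|p_i-p_j|^2-|q_i-q_j|^2\bigr)a_{ij},
\end{align*}
because the symmetric matrix $(a_{ij})$ has vanishing row sums. Thus $\varphi'\ge0$ for $m>1$ and $\varphi'\le0$ for $m<-1$. Letting $m\to\infty$ and $m\to-\infty$ gives \eqref{eq:max} and \eqref{eq:min}, by dominated convergence.
\end{proof}

Assume now that the points $p_i$ are distinct. For $c\in\R^N$ and $s>0$, let
\[
P_i(c):=\{x\in\R^d:\langle x,p_i\rangle+c_i\ge\langle x,p_j\rangle+c_j\text{ for all }j\}
\]
and
\[
v_i(c,s):=\vol\bigl(P_i(c)\cap B(p_i,s)\bigr).
\]
The convex sets $P_i(c)$ are the cells of a power diagram. They cover $\R^d$ and overlap only in hyperplanes. Consequently,
\begin{equation}\label{eq:sum}
\sum_iv_i(c,r_i)\le\vol(U_p)\qquad\text{for every }c\in\R^N.
\end{equation}
Equality holds for $c_i=\frac12(r_i^2-|p_i|^2)$, since then $x\in P_i(c)$ means that $i$ minimizes $|x-p_i|^2-r_i^2$. The choice $c_i^*:=-\frac12|p_i|^2$ gives the Voronoi cells, so that $p_i\in P_i(c^*)$.

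We isolate the properties of $v_i$ that will be used. A continuous function $v:\R^N\times(0,\infty)\to[0,\infty)$, nondecreasing in its second variable, is called a \emph{log-concave Kneser family of order $d$ with centre $c^*$} if
\begin{align}
v\bigl((1-\theta)c+\theta c',(1-\theta)s+\theta s'\bigr)&\ge v(c,s)^{1-\theta}v(c',s')^\theta,\label{eq:K1}\\
v(c,\sigma s)&\le\sigma^d\,v\bigl(c^*+\sigma^{-1}(c-c^*),s\bigr)\label{eq:K2}
\end{align}
for all $c,c'\in\R^N$, $s,s'>0$, $\theta\in(0,1)$ and $\sigma\ge1$. By \eqref{eq:K2} and continuity, $v(c,s)=O(s^d)$ as $s\to\infty$ for each $c$.

The next statement is an instance of McCann's displacement interpolation \cite{McCann}, with Kneser's contraction as the limiting case in which one of the two sets is a point.

\begin{Proposition}\label{prop:cells}
Each $v_i$ is a log-concave Kneser family of order $d$ with centre $c^*$.
\end{Proposition}
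\begin{proof}
Monotonicity in $s$ is clear. Continuity follows by dominated convergence, since spheres and hyperplanes have volume zero. The set
\[
\{(x,c,s):x\in P_i(c),\ |x-p_i|\le s\}
\]
is convex, so \eqref{eq:K1} follows from the Brunn--Minkowski inequality. This convex set contains $(p_i,c^*,0)$. Therefore the homothety $x\mapsto p_i+\sigma^{-1}(x-p_i)$ maps $P_i(c)\cap B(p_i,\sigma s)$ into $P_i(c^*+\sigma^{-1}(c-c^*))\cap B(p_i,s)$, which gives \eqref{eq:K2}.
\end{proof}

Combining \eqref{eq:K2} with \eqref{eq:sum} and its equality case, we recover the known inequality
\begin{equation}\label{eq:dilate}
\vol\Bigl(\bigcup_iB(p_i,\sigma r_i)\Bigr)\le\sigma^d\vol\Bigl(\bigcup_iB(p_i,r_i)\Bigr),\qquad\sigma\ge1.
\end{equation}
It remains true if some centres coincide, as only the largest ball at each centre matters.

Since \eqref{eq:max} holds for all weights, it can be split into one inequality for each cell. The variational argument is the usual one for power diagrams with prescribed masses, cf.~\cite{AHA}.

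\begin{Proposition}\label{prop:assign}
Let $q$ be a contraction of $p$, where the $p_i$ are distinct. Let $E_i\subset B(q_i,r_i)$ be pairwise disjoint Borel sets with $\mu_i:=\vol(E_i)>0$. Then for each $\lambda>0$ there is $c(\lambda)\in\R^N$ such that
\begin{equation}\label{eq:assign}
\int_0^\infty2\lambda s\,e^{-\lambda(s^2-r_i^2)}\,v_i(c(\lambda),s)\,ds\ge\mu_i,\qquad i=1,\dots,N.
\end{equation}
\end{Proposition}
\begin{proof}
Put $\gamma_i(x):=e^{-\lambda(|x-p_i|^2-r_i^2)}$ and $\Phi(w):=\int\max_iw_i\gamma_i(x)\,dx$ for $w\in[0,\infty)^N$. We apply \eqref{eq:max} with the weights $w_ie^{\lambda r_i^2}$. Since $e^{-\lambda(|x-q_i|^2-r_i^2)}\ge1$ on $E_i$, this yields
\[
\Phi(w)\ge\sum_iw_i\mu_i=\langle w,\mu\rangle.
\]
The function $\Phi$ is continuous and homogeneous of degree one. Hence $\Phi(w)/\langle w,\mu\rangle$ attains a minimum $\kappa\ge1$ on $[0,\infty)^N\setminus\{0\}$, at a point $w$, say. If $e_i$ is the $i$-th unit vector, then $\Phi(w+te_i)-\Phi(w)\ge\kappa t\mu_i$ for all $t>0$. Dividing by $t$ and letting $t\to0$, we obtain by dominated convergence
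\[
\int_{C_i}\gamma_i(x)\,dx\ge\mu_i,\quad\text{where }C_i:=\{x:w_i\gamma_i(x)=\max_jw_j\gamma_j(x)\}.
\]
In particular $C_i$ is nonempty, which forces $w_i>0$. Taking logarithms, we see that $C_i=P_i(c(\lambda))$ with
\[
c_i(\lambda):=\frac{\log w_i}{2\lambda}+\frac{r_i^2-|p_i|^2}2 .
\]
By Fubini's theorem, $\int_{C_i}\gamma_i$ equals the left side of \eqref{eq:assign}.
\end{proof}

\section{Comparable radii}\label{sec:comparable}

We want to pass from the averages in \eqref{eq:assign} to values of $v_i$ at the radius $r_i$. For a log-concave Kneser family $v$ and a fixed $r>0$, we split the average into an inner and an outer part,
\begin{align*}
M^-(c,\lambda)&:=\int_0^r2\lambda s\,e^{-\lambda(s^2-r^2)}v(c,s)\,ds,\\
M^+(c,\lambda)&:=\int_r^\infty2\lambda s\,e^{-\lambda(s^2-r^2)}v(c,s)\,ds.
\end{align*}
Both are finite. We first treat the situation where the outer part is large for one value of $\lambda$ and the inner part is large for a slightly bigger one. The parametrization by cumulative masses in the proof is familiar from the Pr\'ekopa--Leindler inequality and from Ball's work \cite{Ball}.

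\begin{Proposition}\label{prop:step}
Let $v$ be a log-concave Kneser family, let $c,c'\in\R^N$, and assume that $0<\lambda<\lambda'\le\lambda+\sqrt\lambda/r$. Then
\[
\min\{M^+(c,\lambda),M^-(c',\lambda')\}\le\frac{2r\lambda'}{\sqrt\lambda}\int_0^1v\bigl((1-\theta)c+\theta c',r\bigr)\frac{d\theta}{\sqrt{\theta(1-\theta)}}.
\]
\end{Proposition}
\begin{proof}
Let $m$ be the minimum on the left. We may assume that $m>0$. Write $g(\theta):=v((1-\theta)c+\theta c',r)$, and for $a>0$ and $0<b<r$ put
\begin{align*}
F(a)&:=2\lambda(r+a)\,e^{-\lambda(2ra+a^2)}\,v(c,r+a),\\
H(b)&:=2\lambda'(r-b)\,e^{\lambda'(2rb-b^2)}\,v(c',r-b).
\end{align*}
The integrals of $F$ and $H$ are $M^+:=M^+(c,\lambda)$ and $M^-:=M^-(c',\lambda')$, respectively.

Given $a$ and $b$, let $\theta:=a/(a+b)$ and $u:=\sqrt{ab}$. Then $(1-\theta)(r+a)+\theta(r-b)=r$, and hence $(r+a)^{1-\theta}(r-b)^\theta\le r$. From \eqref{eq:K1} we get
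\[
g(\theta)\ge v(c,r+a)^{1-\theta}v(c',r-b)^\theta\ge\frac{e^T}{2r\lambda'}\,F(a)^{1-\theta}H(b)^\theta,
\]
where
\begin{align*}
T&:=(1-\theta)\lambda(2ra+a^2)-\theta\lambda'(2rb-b^2)\\
&\phantom{:}=\frac{ab}{a+b}\bigl(\lambda a+\lambda'b-2r(\lambda'-\lambda)\bigr).
\end{align*}
We have $2ab/(a+b)\le u$ and $r(\lambda'-\lambda)\le\sqrt\lambda$. With $z:=\sqrt\lambda\,u$, it follows that
\[
T\ge z^2-z\ge z-1\ge\log z.
\]
Therefore
\begin{equation}\label{eq:g}
g(\theta)\ge\frac{\sqrt\lambda}{2r\lambda'}\;u\,F(a)^{1-\theta}H(b)^\theta.
\end{equation}

Now we let $a$ and $b$ depend on $t\in(0,1)$ through
\[
\int_0^{a(t)}F=tM^+\quad\text{and}\quad\int_{b(t)}^rH=tM^-.
\]
The functions $F$ and $H$ are continuous. Since $v$ is monotone in the radius, each of them is positive on an interval and zero elsewhere. Thus $a$ and $b$ are well defined and of class $C^1$, with $\dot a=M^+/F(a)$ and $\dot b=-M^-/H(b)$. The function $\theta=a/(a+b)$ is strictly increasing, and the inequality of arithmetic and geometric means gives
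\begin{equation}\label{eq:theta}
\frac{\dot\theta}{\sqrt{\theta(1-\theta)}}=\frac{(1-\theta)\dot a+\theta|\dot b|}u\ge\frac{\dot a^{1-\theta}|\dot b|^\theta}u\ge\frac m{u\,F(a)^{1-\theta}H(b)^\theta}.
\end{equation}
Multiplying \eqref{eq:g} by \eqref{eq:theta} and integrating over $t$, we arrive at
\[
\int_0^1g(\theta)\frac{d\theta}{\sqrt{\theta(1-\theta)}}\ge\frac{\sqrt\lambda}{2r\lambda'}\,m.\qedhere
\]
\end{proof}

The following proposition is our Tauberian estimate. It is essential that the measure $\nu$ depends neither on $v$ nor on $r$, so that it serves all cells at once.

\begin{Proposition}\label{prop:tauber}
Let $0<\varrho\le1$ and $c^*\in\R^N$, and let a point $c(\lambda)\in\R^N$ be given for each $\lambda>0$. Then there is a Borel measure $\nu$ on $\R^N$ of total mass at most $55d/\varrho^2$ such that
\[
\inf_{\lambda>0}\int_0^\infty2\lambda s\,e^{-\lambda(s^2-r^2)}v(c(\lambda),s)\,ds\le\int v(c,r)\,d\nu(c)
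\]
for every log-concave Kneser family $v$ of order $d$ with centre $c^*$ and every $r\in[\varrho,1]$.
\end{Proposition}
\begin{proof}
Put $\Lambda:=d/\varrho^2\ge1$. Define $\lambda_0:=1$ and $\lambda_{j+1}:=\lambda_j+\sqrt{\lambda_j}$, and let $J$ be the first index with $\lambda_J\ge\Lambda$. Then $\lambda_J\le2\Lambda$. We abbreviate $c^j:=c(\lambda_j)$.

For $j<J$, let $\alpha_j$ be the image of the measure $(\theta(1-\theta))^{-1/2}d\theta$ on $(0,1)$ under the map $\theta\mapsto(1-\theta)c^j+\theta c^{j+1}$. Let $\beta$ be the image of the measure
\[
4\lambda_J\,\sigma^{d+1}e^{-\lambda_J\varrho^2(\sigma^2-1)}\,d\sigma\quad\text{on }(1,\infty)
\]
under the map $\sigma\mapsto c^*+\sigma^{-1}(c^J-c^*)$. With $\delta_{c^0}$ denoting the unit mass at $c^0$, we set
\[
\nu:=4\delta_{c^0}+\sum_{j<J}4\bigl(\sqrt{\lambda_j}+1\bigr)\alpha_j+\beta.
\]

Each $\alpha_j$ has mass $\pi$, and $\sqrt{\lambda_j}+1\le2(\lambda_{j+1}-\lambda_j)$. So the middle term has mass at most $8\pi(\lambda_J-1)$. For $\sigma\ge1$ we have
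\[
\sigma^d\le e^{d(\sigma^2-1)/2}\le e^{\lambda_J\varrho^2(\sigma^2-1)/2},
\]
so the mass of $\beta$ is at most $4/\varrho^2$. Altogether,
\[
\nu(\R^N)\le4+8\pi(2\Lambda-1)+4\Lambda\le55\Lambda.
\]

Now fix $v$ and $r$, and let $\mu$ be the infimum in the assertion. Writing $M_j^\pm:=M^\pm(c^j,\lambda_j)$, we have $M_j^-+M_j^+\ge\mu$ for all $j$. If $M_0^-\ge\mu/2$, then the monotonicity of $v$ yields
\[
\mu\le2M_0^-\le2\bigl(e^{r^2}-1\bigr)v(c^0,r)\le4v(c^0,r),
\]
and we are done. Otherwise $M_0^+\ge\mu/2$, and we let $j$ be the largest index in $\{0,\dots,J\}$ with $M_j^+\ge\mu/2$.

If $j<J$, then $M_{j+1}^-\ge\mu/2$. Proposition~\ref{prop:step} applies because $r\le1$, and it gives
\[
\mu\le\frac{4\lambda_{j+1}}{\sqrt{\lambda_j}}\int v(c,r)\,d\alpha_j(c)=4\bigl(\sqrt{\lambda_j}+1\bigr)\int v(c,r)\,d\alpha_j(c).
\]
If $j=J$, we substitute $s=\sigma r$ and use $\varrho\le r\le1$ together with the Kneser property \eqref{eq:K2}:
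\[
\mu\le2M_J^+=\int_1^\infty4\lambda_Jr^2\sigma\,e^{-\lambda_Jr^2(\sigma^2-1)}v(c^J,\sigma r)\,d\sigma\le\int v(c,r)\,d\beta(c).
\]
In each case $\mu\le\int v(c,r)\,d\nu(c)$.
\end{proof}

\begin{Theorem}\label{thm:comparable}
Let $q$ be a contraction of $p$ in $\R^d$, and let $\varrho:=\min_ir_i/\max_ir_i$. Then
\[
\vol(U_q)\le\frac{55\,d}{\varrho^2}\,\vol(U_p).
\]
\end{Theorem}
\begin{proof}
After scaling, all radii lie in $[\varrho,1]$. Number the balls by decreasing radius, and put
\[
E_i:=B(q_i,r_i)\setminus\bigcup_{j<i}B(q_j,r_j),\qquad\mu_i:=\vol(E_i).
\]
Then $\vol(U_q)=\sum_i\mu_i$. We delete all indices with $\mu_i=0$. This leaves the sum unchanged and does not enlarge $U_p$. The remaining points $p_i$ are distinct, since $p_i=p_j$ with $j<i$ implies $q_i=q_j$ and hence $E_i=\emptyset$.

Choose $c(\lambda)$ according to Proposition~\ref{prop:assign}, and let $\nu$ be the corresponding measure from Proposition~\ref{prop:tauber}. By Proposition~\ref{prop:cells} and \eqref{eq:assign}, we have $\mu_i\le\int v_i(c,r_i)\,d\nu(c)$ for every $i$. Summing over $i$ and using \eqref{eq:sum}, we conclude that
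\[
\vol(U_q)\le\int\sum_iv_i(c,r_i)\,d\nu(c)\le\nu(\R^N)\vol(U_p).\qedhere
\]
\end{proof}

\begin{Theorem}\label{thm:parallel}
Let $A\subset\R^d$ be nonempty and bounded, and let $f:A\to\R^d$ be $1$-Lipschitz. Then
\[
V_{f(A)}(r)\le55\,d\;V_A(r)\qquad\text{for all }r>0.
\]
\end{Theorem}
\begin{proof}
Given $\eps>0$, choose a finite set $E\subset A$ with $A\subset E_\eps$. Then $f(A)_r\subset f(E)_{r+\eps}$. By \eqref{eq:dilate} and Theorem~\ref{thm:comparable},
\[
V_{f(A)}(r)\le(1+\eps/r)^dV_{f(E)}(r)\le(1+\eps/r)^d\,55\,d\;V_A(r).
\]
Now let $\eps\to0$.
\end{proof}

\begin{Remark}
\emph{
We have not tried to optimize the constant. For $\varrho=1$, one may stop in the proof of Proposition~\ref{prop:tauber} at the first index with $\lambda_J\ge\frac d2+\sqrt d$. Then $\lambda_J=\frac d2+O(\sqrt d)$ and $J=O(\sqrt d)$. The middle term of $\nu$ has mass $4\pi(\lambda_J-1+J)$, and $\beta$ has mass at most $2\lambda_J/(\lambda_J-\frac d2)$. Hence the factor $55d$ in Theorem~\ref{thm:parallel} can be replaced by $2\pi d+O(\sqrt d)$.
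}
\end{Remark}

\section{General radii}\label{sec:general}

The bound in Theorem~\ref{thm:comparable} deteriorates when the radii are of different orders of magnitude. However, a ball that meets a much larger one is swallowed by a slight dilation of the latter, and \eqref{eq:dilate} controls the cost of this dilation. So only about $\log d$ scales interact, and a selection of Vitali type gives the following result.

\begin{Theorem}\label{thm:general}
Let $q$ be a contraction of $p$ in $\R^d$, and let $r_1,\dots,r_N>0$ be arbitrary. Then
\[
\vol(U_q)\le1700\,d\,(\log_2d+2)\,\vol(U_p).
\]
\end{Theorem}
\begin{proof}
For a set $S$ of indices, let $U_p(S)$ and $U_q(S)$ be the unions of the corresponding balls. We say that $i$ has level $k$ if $2^{k-1}<r_i\le2^k$. Put $\ell:=\lceil\log_2d\rceil+1$, and divide the indices into $\ell$ classes according to their level modulo $\ell$. Let $S$ be one of these classes. If $i,j\in S$ and $i$ has a lower level than $j$, then $r_i\le2^{1-\ell}r_j\le r_j/d$.

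We go through the levels of $S$ in decreasing order. An index $i$ is discarded if $B(p_i,r_i)$ meets a ball $B(p_j,r_j)$, where $j$ has a higher level and has been kept. Otherwise $i$ is kept. Let $S_k$ be the set of kept indices of level $k$. By construction, the sets $U_p(S_k)$ are pairwise disjoint.

If $i$ is discarded because of $j$, then $|q_i-q_j|\le|p_i-p_j|\le r_i+r_j$, and therefore
\[
B(q_i,r_i)\subset B\bigl(q_j,(1+2/d)r_j\bigr).
\]
We apply \eqref{eq:dilate} to the kept balls with $\sigma=1+2/d$, and then Theorem~\ref{thm:comparable} to each $S_k$, for which $\varrho\ge\frac12$. This gives
\begin{align*}
\vol(U_q(S))&\le e^2\sum_k\vol(U_q(S_k))\\
&\le220\,e^2d\sum_k\vol(U_p(S_k))\le220\,e^2d\,\vol(U_p).
\end{align*}
The assertion follows by summing over the $\ell\le\log_2d+2$ classes, since $220\,e^2<1700$.
\end{proof}

\section{Intersections of balls}\label{sec:inter}

For intersections no decomposition into cells is necessary, and a single value of $\lambda$ suffices. The Tauberian step reduces to a standard estimate for convex functions.

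\begin{Proposition}\label{prop:convex}
Let $\psi:\R^d\to\R$ be convex with $\psi(x)\to\infty$ as $|x|\to\infty$. Then
\[
\inf_{\lambda>0}\int_{\R^d}e^{-\lambda\psi(x)}\,dx\le\frac{d!\,e^d}{d^d}\,\vol(\{\psi\le0\}).
\]
\end{Proposition}
\begin{proof}
The integrals are finite, since $\psi$ grows at least linearly. If $\psi\ge0$, they tend to $\vol(\{\psi=0\})$ as $\lambda\to\infty$, and the claim follows. So assume that $\min\psi<0$, and let $W(y):=\vol(\{\psi\le y\})$. By the Brunn--Minkowski inequality, $W^{1/d}$ is concave on $[\min\psi,\infty)$. It is positive at $0$ and unbounded, so a supporting line at $0$ has positive slope. Hence there is $\lambda>0$ such that $W(y)\le W(0)(1+\lambda y/d)_+^d$ for all $y\in\R$. For this $\lambda$,
\[
\int_{\R^d}e^{-\lambda\psi}=\int_\R\lambda e^{-\lambda y}W(y)\,dy\le W(0)\int_{-d}^\infty e^{-z}\Bigl(1+\frac zd\Bigr)^ddz=\frac{d!\,e^d}{d^d}\,W(0).\qedhere
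\]
\end{proof}

\begin{Theorem}\label{thm:inter}
Let $q$ be a contraction of $p$ in $\R^d$, and let $r_1,\dots,r_N>0$ be arbitrary. Then
\[
\vol(I_p)\le\frac{d!\,e^d}{d^d}\,\vol(I_q)\le e\sqrt d\,\vol(I_q).
\]
\end{Theorem}
\begin{proof}
Let $\psi_p(x):=\max_i(|x-p_i|^2-r_i^2)$, so that $I_p=\{\psi_p\le0\}$, and define $\psi_q$ in the same way. By \eqref{eq:min} with $w_i=e^{\lambda r_i^2}$,
\[
\vol(I_p)\le\int e^{-\lambda\psi_p}\le\int e^{-\lambda\psi_q}\qquad\text{for all }\lambda>0.
\]
Apply Proposition~\ref{prop:convex} to $\psi_q$, and use $d!\le e\sqrt d\,(d/e)^d$.
\end{proof}

In both Theorem~\ref{thm:parallel} and Theorem~\ref{thm:inter}, the remaining factor arises solely in the passage from Gaussian averages to a single radius. The following problem lies between these results and the full conjectures.

\begin{question}
Do Theorems~\ref{thm:parallel} and~\ref{thm:inter} hold with a factor that does not depend on the dimension?
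\end{question}

\section{Strict contractions}\label{sec:strict}

A polynomial factor corresponds to a change of scale of relative size $d^{-1}\log d$. For a set that is itself a parallel set, it can therefore be absorbed into the Lipschitz constant. This gives the conjectured inequality exactly, with no assumption on the existence of a continuous motion.

\begin{Theorem}\label{thm:strict}
Let $E\subset\R^d$ be nonempty and bounded, let $r,s>0$ and $A:=E_s$. If $f:A\to\R^d$ is $L$-Lipschitz with
\[
0<L\le1-\Bigl(1+\frac rs\Bigr)\frac{\log(55d)}d,
\]
then $V_{f(A)}(r)\le V_A(r)$.
\end{Theorem}
\begin{proof}
We have $A_t=E_{s+t}$ for all $t>0$. Apply Theorem~\ref{thm:parallel} to the map $f/L$ at the radius $r/L$, and then Kneser's inequality $V_E(\sigma t)\le\sigma^dV_E(t)$ with $t=s+r$. This yields
\[
V_{f(A)}(r)\le55\,d\,L^d\,V_E(s+r/L)\le55\,d\,\Bigl(\frac{Ls+r}{s+r}\Bigr)^dV_A(r).
\]
By the assumption on $L$, the expression in parentheses is at most $1-d^{-1}\log(55d)$. Its $d$-th power is therefore at most $1/(55d)$.
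\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} G.~Aishwarya and D.~Li, The Kneser--Poulsen phenomena for entropy, \emph{Int. Math. Res. Not. IMRN} (2025).

\bibitem{AHA} F.~Aurenhammer, F.~Hoffmann and B.~Aronov, Minkowski-type theorems and least-squares clustering, \emph{Algorithmica} \textbf{20} (1998), 61--76.

\bibitem{Ball} K.~Ball, Logarithmically concave functions and sections of convex sets in $\R^n$, \emph{Studia Math.} \textbf{88} (1988), 69--84.

\bibitem{BC} K.~Bezdek and R.~Connelly, Pushing disks apart -- the Kneser--Poulsen conjecture in the plane, \emph{J. Reine Angew. Math.} \textbf{553} (2002), 221--236.

\bibitem{BN} K.~Bezdek and M.~Nasz\'odi, The Kneser--Poulsen conjecture for special contractions, \emph{Discrete Comput. Geom.} \textbf{60} (2018), 967--980.

\bibitem{Csikos} B.~Csik\'os, On the volume of the union of balls, \emph{Discrete Comput. Geom.} \textbf{20} (1998), 449--461.

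\bibitem{FM} M.~Fradelizi and A.~Marsiglietti, On the analogue of the concavity of entropy power in the Brunn--Minkowski theory, \emph{Adv. in Appl. Math.} \textbf{57} (2014), 1--20.

\bibitem{Gorbovickis} I.~Gorbovickis, Strict Kneser--Poulsen conjecture for large radii, \emph{Geom. Dedicata} \textbf{162} (2013), 95--107.

\bibitem{Gromov} M.~Gromov, Monotonicity of the volume of intersection of balls, in: \emph{Geometrical Aspects of Functional Analysis}, Lecture Notes in Math. 1267, Springer, 1987, 1--4.

\bibitem{Kahane} J.-P.~Kahane, Une in\'egalit\'e du type de Slepian et Gordon sur les processus gaussiens, \emph{Israel J. Math.} \textbf{55} (1986), 109--110.

\bibitem{KW} V.~Klee and S.~Wagon, \emph{Old and New Unsolved Problems in Plane Geometry and Number Theory}, Mathematical Association of America, 1991.

\bibitem{Kneser} M.~Kneser, Einige Bemerkungen \"uber das Minkowskische Fl\"achenma\ss, \emph{Arch. Math.} \textbf{6} (1955), 382--390.

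\bibitem{McCann} R.~J.~McCann, A convexity principle for interacting gases, \emph{Adv. Math.} \textbf{128} (1997), 153--179.

\bibitem{Mourtada} J.~Mourtada, Universal coding, intrinsic volumes, and metric complexity, arXiv:2303.07279.

\bibitem{Poulsen} E.~T.~Poulsen, Problem 10, \emph{Math. Scand.} \textbf{2} (1954), 346.

\bibitem{RW} J.~Rataj and S.~Winter, Characterization of Minkowski measurability in terms of surface area, \emph{J. Math. Anal. Appl.} \textbf{400} (2013), 120--132.

\bibitem{Stacho} L.~L.~Stach\'o, On the volume function of parallel sets, \emph{Acta Sci. Math. (Szeged)} \textbf{38} (1976), 365--374.

\end{thebibliography}
\end{document}
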